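# Heat kernels under compact surgery

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k(t)$ be the on-diagonal heat kernel of a non-negative Schrödinger operator on a non-compact manifold, and let $g(t)=1+\int_0^t k$. We show that, under a mild non-degeneracy condition, the large-time order of $k/g^2$ depends only on the operator near infinity and is additive over ends. No curvature, volume doubling or global Harnack hypothesis is used. This proves the conjecture of Grigor'yan, Ishiwata and Saloff-Coste on the heat kernel of a connected sum, in a stronger form. We also prove, with a sharp rate, the conjectures of Krejčiřík–Zuazua and Fraas–Krejčiřík–Pinchover that a Hardy inequality accelerates the heat flow, for all compact perturbations of symmetric operators in arbitrary geometry. We show that the unrestricted Fraas–Krejčiřík–Pinchover conjecture and their conjecture on equivalence of heat kernels are false. Finally, we prove Krejčiřík's conjecture on curved wedges.

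## 1. Introduction

In his study of curved wedges, Krejčiřík [K] remarks that there is no general theory of the heat semigroup under compactly supported perturbations. This paper develops such a theory for the large-time decay of symmetric operators.

### Setting

Let $(M,\mu)$ be a connected non-compact Riemannian manifold with a smooth positive density. It need not be complete, so Dirichlet problems in domains are included. Let $P=-\Delta_\mu+V$ with $V$ smooth and real, and assume
$$Q[\psi]=\int(|\nabla\psi|^2+V\psi^2)\,d\mu\ge0\qquad(\psi\in C_c^\infty(M)).$$
We take the Friedrichs extension, with heat kernel $p(t,x,y)$. Fix $o\in M$ and put, for $t\ge0$,
$$k(t)=p(t+1,o,o),\qquad g(t)=1+\int_0^tk(s)\,ds,\qquad \kappa(t)=\frac{k(t)}{g(t)^2}.$$
The operator is *critical* if $g(\infty)=\infty$. Otherwise it is *subcritical*, which is equivalent to the existence of a Hardy inequality. For $V=0$ these notions are parabolicity and non-parabolicity. Constants in $\lesssim$ and $\asymp$ may depend on the operators and on fixed auxiliary data, but never on time.

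We write $P=P_1\#\cdots\#P_\ell$ if there are non-empty compact sets $K\subset M$, $K_i\subset M_i$ and a diffeomorphism $M\setminus K\to\bigsqcup_i(M_i\setminus K_i)$ preserving metric, measure and potential. We also require that a sequence tends to infinity in $M$ exactly when its image tends to infinity in $\bigsqcup_i M_i$; this is automatic for complete manifolds. If $\ell=1$, we say that the operators *agree near infinity*. Inside the compact sets the topology, metric, measure and potential may all change.

### Previous results

**Connected sums.** Let $V=0$, and let each $M_i$ be complete and satisfy the two-sided Li–Yau estimate. Write $\mathrm{vol}_i(r)$ for the volume of the ball of radius $r$ about a base point of $M_i$, and set $h_i(r)=1+\big(\int_1^r s\,ds/\mathrm{vol}_i(s)\big)_+$. Assume that each parabolic $M_i$ has relatively connected annuli (RCA). Grigor'yan, Ishiwata and Saloff-Coste [GIS3, §2.4] conjectured that
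$$p(t,o,o)\asymp\frac{\min_i h_i(\sqrt t)^2}{\min_i \mathrm{vol}_i(\sqrt t)\,h_i(\sqrt t)^2}\qquad(t>0).\tag{1}$$
For non-parabolic $M$ this is a theorem of Grigor'yan and Saloff-Coste [GS2]. For parabolic $M$ it was known under further regularity and ordering conditions on the volume functions [GIS1, GIS3]. Explicit examples in which the lower bound was left open appear in [GIS2, §3].

**Hardy inequalities.** Let $P$ be subcritical and $P_0$ critical. Krejčiřík and Zuazua [KZ] conjectured that, for some weight $\omega$, the ratio of the norms of $e^{-tP}$ and $e^{-tP_0}$ from $L^2(\omega\mu)$ to $L^2(\mu)$ tends to zero. Fraas, Krejčiřík and Pinchover [FKP, Conjecture 1] conjectured that $p/p_0\to0$ locally uniformly. In the symmetric case they proved this, without a rate, when $P-P_0$ is a non-negative potential, and more generally under an a priori comparison of the two kernels. Rates were known in Euclidean space [M] and in Li–Yau geometry with RCA [GS1, GMS].

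**Stability.** It was conjectured in [FKP, Conjecture 3] and [GP, Conjecture 1.1] that subcritical operators agreeing outside a compact set have comparable heat kernels; [GP] also requires equal bottoms of the spectra. Ganguly and Pinchover [GP, Theorem 2.5] proved this for potential perturbations when *both* kernels satisfy the doubling condition $k(t)\lesssim k(2t)$. One doubling condition suffices if the perturbation is small or non-negative.

### New results

We say that $P$ satisfies **(N)** if, for some $\gamma<1$,
$$g(T)\lesssim (T/t)^\gamma g(t)\qquad(T\ge t>0).$$
Every subcritical operator satisfies (N). The condition excludes only critical operators that are close to positive recurrence on long ranges of scales.

**Theorem A (surgery).** *Let $P=P_1\#\cdots\#P_\ell$. There is $A\ge1$ such that the following hold for all $t\ge0$.*

1. *If $P$ satisfies (N), or if all $P_i$ are critical, then $\kappa(At)\lesssim\sum_i\kappa_i(t)$.*
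2. *If $P_i$ satisfies (N), then $\kappa_i(At)\lesssim\kappa(t)$.*
3. *If $P$ and all $P_i$ are critical, then $g\asymp\min_i g_i$.*

Some hypothesis is needed in parts 1 and 2. A critical compact perturbation of $-\Delta$ on $\mathbb R^5$ has an $L^2$ ground state, so $\kappa\asymp t^{-2}$, whereas $-\Delta$ has $\kappa\asymp t^{-5/2}$.

**Corollary B (connected sums).** *Let $V=0$. For arbitrary weighted manifolds $M_i$,*
$$k(At)\lesssim\min_i g_i(t)^2\,\sum_i\frac{k_i(t)}{g_i(t)^2}.$$
*If there are $\delta,N>0$ such that $(t/T)^N\lesssim k_i(T)/k_i(t)\lesssim(t/T)^\delta$ for $T\ge t\ge1$ and all $i$, then*
$$k(t)\asymp\min_i g_i(t)^2\,\sum_i\frac{k_i(t)}{g_i(t)^2}.\tag{2}$$
*In particular, conjecture (1) is true, even without RCA.*

The hypothesis of (2) concerns a single point of each summand, so it also covers sub-Gaussian ends. For Li–Yau ends with RCA, (1) was the missing input in the off-diagonal gluing estimates of [GS2]; see [GIS2, §2.2].

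**Theorem C (a Hardy inequality accelerates decay).** *Let $P_0$ be critical and $P$ subcritical. Suppose that $P$ agrees near infinity with $P_0+U$ for some smooth $U\ge0$. Then*
$$k(t)\lesssim k_0(t)/g_0(t)^2.$$
*If the operators act on the same manifold, then $p/p_0=O(g_0(t)^{-2})\to0$ locally uniformly, and the Krejčiřík–Zuazua ratio is $O(g_0(t)^{-1})\to0$ for every sufficiently large continuous weight.*

Nothing is assumed about the geometry or about the sign of the compact perturbation. The rate is sharp: if $U=0$, $P_0$ satisfies (N) and $k_0$ is doubling, Theorem A(2) gives $k\asymp k_0/g_0^2$.

**Theorem D (stability).** *Let $P_1,P_2$ be subcritical and agree near infinity, with $\inf\sigma(P_1)=0$. For every $\varepsilon\in(0,1)$,*
$$k_1((1+\varepsilon)t)\lesssim k_2(t)\lesssim k_1((1-\varepsilon)t).$$

If $k_1$ is doubling, it follows that $k_2\asymp k_1$. This removes the doubling hypothesis on the perturbed kernel from [GP, Theorem 2.5(3)].

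**Theorem E (counterexamples).** *Among Schrödinger operators on $\mathbb R$ with bounded smooth potentials, there exist:*

1. *a critical $P_0$ and a subcritical $P$ with $\limsup_{t\to\infty}k/k_0=\infty$;*
2. *subcritical $P_1$ and $P_2=P_1+W$, with $0\le W\in C_c^\infty$ and $\inf\sigma(P_1)=\inf\sigma(P_2)=0$, such that $\liminf_{t\to\infty}k_2/k_1=0$.*

Thus [FKP, Conjectures 1 and 3] and [GP, Conjecture 1.1] are false as stated, and one cannot take $\varepsilon=0$ in Theorem D.

Section 7 proves the conjecture of [K], where the perturbation reaches the boundary (Theorem F). We do not treat non-symmetric operators, or the norm conjecture of [KZ] for two unrelated operators.

**Method.** In renewal theory, differentiating $G=1/(1-F)$ gives $G'=G^2F'$. The first identity is useless near criticality if $F$ is known only up to a constant factor. The second involves only positive convolutions. We show that it holds up to constants on every manifold, and we invert it using log-convexity and a truncated exponential moment, in the spirit of the Fuk–Nagaev inequality. Derivatives of the resolvent were used for upper bounds in [GIS1].

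## 2. Preliminaries

The equation $Pu=0$ has a positive solution, and conjugation by it turns $P$ into a weighted Laplacian. Hence the standard theory [G1] applies. In particular, $p$ is the increasing limit of the Dirichlet kernels of a smooth relatively compact exhaustion $(\Omega_j)$, and $-t^{-1}\log k(t)\to\inf\sigma(P)$.

By the spectral theorem, $p(t,o,o)$ and $\langle\rho,e^{-tP}\rho\rangle$, for $\rho\ne0$, are positive, non-increasing and log-convex in $t$. So $g$ is concave, and
$$tk(t)\le g(t),\qquad g(At)\le Ag(t)\quad(A\ge1).$$
Moreover, $\kappa$ is non-increasing and log-convex, and
$$\int_t^\infty\kappa=\frac1{g(t)}-\frac1{g(\infty)},\qquad t\kappa(t)\le\frac1{g(t)}.\tag{3}$$
If $\inf\sigma(P)=0$, for instance if $P$ is critical, log-convexity gives $k(t+s)/k(t)\to1$ as $t\to\infty$, locally uniformly in $s$.

**Lemma 1.**

(a) *$p(t,x,y)\asymp k(t)$ for $t\ge1$ and $x,y$ in any compact set.*

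(b) *Let $0\le\rho\in C_c(M)$, $\rho\neq0$, and $u(t)=e^{-tP}\rho$. For all $t\ge0$ we have $u(t,\cdot)\lesssim k(t)$ on compact sets, $u(t,\cdot)\asymp k(t)$ on compact subsets of $\{\rho>0\}$, and $\langle\rho,u(t)\rangle\asymp k(t)$.*

(c) *There is a continuous $\omega_0>0$ such that, for every continuous $\omega\ge\omega_0$ and $t\ge1$,*
$$\|e^{-tP}\|^2_{L^2(\omega\mu)\to L^2(\mu)}\asymp k(2t).$$

*Proof.* Part (a) is due to Davies [D]. The local parabolic Harnack inequality in each variable, together with monotonicity, gives
$$p(t-\tfrac12,o,o)\lesssim p(t,x,y)\lesssim p(t+1,o,o)\le p(t-\tfrac12,o,o).$$
Part (b) follows from (a) for $t\ge1$, and from continuity and positivity for $t\le1$.

For (c), the function $C(x)=\sup_{t\ge1}p(t,x,x)/k(t)$ is locally bounded. Choose $\omega_0$ with $\int C/\omega_0\,d\mu<\infty$. The squared Hilbert–Schmidt norm is then $\int p(2t,x,x)\,\omega^{-1}d\mu\lesssim k(2t)$. For the lower bound, use $\|u(t)\|^2=\langle\rho,u(2t)\rangle$. ∎

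## 3. The convolution relation

Take non-empty compact sets $K,L$ with $K\subset\operatorname{int}L$. Finitely many components $O^\alpha$ of $M\setminus K$ meet the compact set $\partial L$. Since $M$ is connected, they cover $M\setminus L$. Put $E^\alpha=O^\alpha\setminus L$. Its boundary is the compact set $O^\alpha\cap\partial L$.

Choose $W^\alpha\in C_c^\infty(O^\alpha)$ with $0\le W^\alpha\le1$ and $W^\alpha=1$ on $\partial E^\alpha$. Let $H^\alpha$ be the Friedrichs extension of $P+W^\alpha$ on $O^\alpha$, and define
$$v^\alpha(t)=e^{-tH^\alpha}W^\alpha,\qquad f(t)=\sum_\alpha\langle W^\alpha,v^\alpha(t)\rangle,\qquad\tilde f(t)=tf(t).$$
The function $f$ is positive, non-increasing and log-convex. It involves only the operator outside $K$.

Suppose that $P=P_1\#\cdots\#P_\ell$, with $K$ as in that definition. Let $L_i\subset M_i$ be the union of $K_i$ and the part of the image of $L\setminus K$ lying in $M_i$. The condition on sequences shows that $L_i$ is a compact neighbourhood of $K_i$. We may therefore use the same $O^\alpha$ and $W^\alpha$ for the summands, and then
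$$f=f_1+\dots+f_\ell.\tag{4}$$

Let $dg$ denote the measure $\delta_0+k(s)\,ds$ on $[0,\infty)$, and let $*$ denote convolution in time.

**Proposition 2.** *For every $P$ and all $t>0$,*
$$t\,k(t)\asymp(\tilde f*dg*dg)(t).\tag{5}$$

*Proof.* For an $L^2$-valued function $u$, put
$$[u](t)=\int_0^t\langle u(s),u(t-s)\rangle\,ds.$$
If $u=e^{-tP}\rho$ is as in Lemma 1, the semigroup law gives $[u](t)=t\langle\rho,u(t)\rangle\asymp tk(t)$. In the same way $\sum_\alpha[v^\alpha]=\tilde f$. Set $w^\alpha=v^\alpha*dg$. By Tonelli's theorem,
$$\sum_\alpha[w^\alpha]=\tilde f*dg*dg.$$
By Duhamel's formula,
$$(\partial_t+P+W^\alpha)w^\alpha=kW^\alpha\ \text{ in }O^\alpha,\qquad w^\alpha(0)=W^\alpha.$$

*Lower bound.* Take $\rho=1$ on the supports of all the $W^\alpha$. On $O^\alpha$, domain monotonicity and Lemma 1(b) give
$$u(t)=e^{-t(P+W^\alpha)}\rho+\int_0^te^{-(t-s)(P+W^\alpha)}W^\alpha u(s)\,ds\gtrsim w^\alpha(t).$$
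The sets $O^\alpha$ are disjoint, so $[u]\gtrsim\sum_\alpha[w^\alpha]$.

*Upper bound.* Now take $\rho=1$ on $L$ and $\rho=W^\alpha$ on $E^\alpha$. This function is continuous and compactly supported.

We have $v^\alpha\ge c>0$ on $[0,1]\times\partial E^\alpha$. Hence, on $\partial E^\alpha$, we have $w^\alpha\ge c$ for $t\le1$, and $w^\alpha(t)\ge c\int_0^1k(t-s)\,ds\ge ck(t)$ for $t\ge1$. By Lemma 1(b) there is therefore $C\ge1$ such that, at all times,
$$u\le Cw^\alpha\ \text{ on }\partial E^\alpha,\qquad u\le Ck\ \text{ on }\operatorname{supp}W^\alpha.$$
Let $u_j\le u$ be the Dirichlet solution in $\Omega_j$ with datum $\rho$, for large $j$. In $E^\alpha\cap\Omega_j$,
$$(\partial_t+P+W^\alpha)(Cw^\alpha-u_j)=W^\alpha(Ck-u_j)\ge0,$$
and $Cw^\alpha-u_j\ge0$ on the parabolic boundary. The maximum principle, followed by $j\to\infty$, gives $u\le Cw^\alpha$ on $E^\alpha$. Since $u\lesssim k$ on $L$, we obtain
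$$tk(t)\lesssim(k*k)(t)+(\tilde f*dg*dg)(t).$$

It remains to absorb $k*k$. For $t\le2$, we have $(k*k)(t)\lesssim t\lesssim\tilde f(t)$. For $t\ge2$, note that
$$\frac{(k*k)(t)}t=\int_0^1k(t\sigma)\,k(t(1-\sigma))\,d\sigma$$
is non-increasing. Thus $(k*k)(t)\le2(k*k)(t-s)$ for $0\le s\le1$. Integrating against $\tilde f(s)\,ds$ gives $(k*k)(t)\lesssim(\tilde f*k*k)(t)$. ∎

**Corollary 3.** *For every $P$:*

(a) *$f\lesssim\kappa$. In particular, $f$ is integrable.*

(b) *For $t>0$,*
$$\frac1{g(t)}\asymp F(t):=\frac1{g(\infty)}+\int_0^\infty\min(1,s/t)\,f(s)\,ds.$$

(c) *There is $c_0>0$ such that, for all $T,z>0$,*
$$g(T)\int_0^T(e^{zs}-1)f(s)\,ds\le c_0\quad\Longrightarrow\quad k(T)\int_0^Te^{zs}\,ds\le2g(T).$$

*Proof.* (a) The right side of (5) is at least $\frac t2f(t)g(t/4)^2\ge\frac t{32}f(t)g(t)^2$.

(b) Put $G(\lambda)=\int e^{-\lambda s}\,dg(s)$. The Laplace transform of (5) reads
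$$(1/G)'(\lambda)\asymp\int_0^\infty se^{-\lambda s}f(s)\,ds.$$
Integrating over $0<\lambda<1/t$ gives
$$\frac1{G(1/t)}-\frac1{g(\infty)}\asymp\int_0^\infty(1-e^{-s/t})f(s)\,ds.$$
Finally, $e^{-1}g(t)\le G(1/t)\le g(t)+tk(t)\le2g(t)$.

(c) Put $\Gamma(z)=\int_{[0,T]}e^{zs}\,dg(s)$. By (5),
$$\Gamma'(z)\le C\,\Gamma(z)^2\int_0^Tse^{zs}f(s)\,ds,$$
with $C$ independent of $T$ and $z$. Hence
$$\frac1{g(T)}-\frac1{\Gamma(z)}\le C\int_0^T(e^{zs}-1)f(s)\,ds.$$
With $c_0=1/(2C)$, the hypothesis gives $\Gamma(z)\le2g(T)$. On the other hand, $\Gamma(z)\ge k(T)\int_0^Te^{zs}ds$. ∎

## 4. Inverting the relation

**Lemma 4.** *Let $\beta$ be positive, non-increasing, log-convex and integrable on $[0,\infty)$. Let $b\ge0$ and $B(t)=b+\int_t^\infty\beta$. Suppose that*
$$f\lesssim\beta,\qquad t\beta(t)\lesssim B(t),\qquad B\asymp1/g.$$
*Then $\kappa(At)\lesssim\beta(t)$ for some $A\ge1$.*

*Proof.* Fix $D\ge1$ with $s\beta(s)\le DB(s)$ for all $s$. We shall choose $A\ge4$ below; the constants $C$ in this proof do not depend on $A$ or $t$. Given $t>0$, define $m$ by
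$$t\beta(t)=e^{-m}B(t).$$
If $m\le m_0:=\max(2D,2\log A)$, then (3) gives
$$\kappa(At)\le\kappa(t)\le CB(t)/t\le Ce^{m_0}\beta(t).$$
So assume $m>m_0$.

*Step 1: an exponential moment on $[0,t]$.* Put $\zeta=m/(2t)$ and $\sigma=D/\zeta<t$. Then
$$\beta(\sigma)\le\zeta B(\sigma),\qquad\beta(t)\le e^{-m}\zeta B(\sigma).$$
Since $m/(t-\sigma)\ge2\zeta$, log-convexity gives
$$\beta(s)\le\zeta B(\sigma)e^{-2\zeta(s-\sigma)}\qquad(\sigma\le s\le t).$$
Integrating yields $B(\sigma)-B(t)\le B(\sigma)/2$, that is, $B(\sigma)\le2B(t)$. The same bound yields $\int_\sigma^te^{\zeta s}\beta(s)\,ds\le e^DB(\sigma)$. By Corollary 3(b),
$$\int_0^\sigma(e^{\zeta s}-1)f(s)\,ds\le e^D\int_0^\sigma\frac s\sigma f(s)\,ds\le CB(\sigma).$$
Therefore
$$\int_0^t(e^{\zeta s}-1)f(s)\,ds\le CB(t).\tag{6}$$

*Step 2: choice of the exponent.* Put $T=At$. Since $A^{-2}e^m>1$, there is $y>0$ with $(e^y-1)/y=A^{-2}e^m$. Since $(e^{2m}-1)/(2m)\ge e^m$, we have $y\le2m$. Set $z=y/T$. Then
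$$z\le\frac{4\zeta}A,\qquad\int_0^Te^{zs}\,ds=\frac{B(t)}{A\beta(t)}.$$
By convexity, $e^{zs}-1\le\frac4A(e^{\zeta s}-1)$. Using (6) on $[0,t]$ and $f\le C\beta(t)$ on $[t,T]$, we get
$$\int_0^T(e^{zs}-1)f(s)\,ds\le\frac CA\,B(t).$$
Moreover,
$$B(T)\ge B(t)-T\beta(t)=(1-Ae^{-m})B(t)\ge B(t)/2,$$
so $g(T)\le C/B(t)$. Hence the hypothesis of Corollary 3(c) holds once $A$ is a sufficiently large constant. Its conclusion is
$$k(T)\le2A\,g(T)\,\beta(t)/B(t)\lesssim g(T)^2\beta(t).\qquad∎$$

**Proposition 5.** *If $P$ satisfies (N), then for some $A\geq1$,*
$$\kappa(At)\lesssim f(t)\lesssim\kappa(t).$$
*If $P$ is subcritical and $\inf\sigma(P)=0$, this holds for every $A>1$.*

*Proof.* The second inequality is Corollary 3(a). Put $B(t)=1/g(\infty)+\int_t^\infty f$, so that $B\le F$. For $R\ge1$, condition (N) and Corollary 3(b) give
$$cR^{-\gamma}F(t)\le F(Rt)\le B(t)+R^{-1}F(t).$$
Taking $R$ large gives $B\asymp F\asymp1/g$. Also $tf\lesssim t\kappa\le1/g$. Lemma 4 with $\beta=f$ proves the first assertion.

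Now let $P$ be subcritical with $\inf\sigma(P)=0$, so that $\kappa\asymp k$. Write $tf(t)=e^{-m}$ and let $t\to\infty$. Since $f$ is monotone and integrable, $sf(s)\to0$, so $m\to\infty$. By the first assertion $f$ decays subexponentially, so $m=o(t)$. Therefore
$$\sigma:=t/m\to\infty,\qquad\eta:=\max\{\sigma f(\sigma),1/m\}\to0.$$
We have $f(\sigma)\le\eta/\sigma$ and $f(t)\le e^{-m}\eta/\sigma$. By log-convexity,
$$f(s)\le(\eta/\sigma)e^{-(s-\sigma)/\sigma}\qquad(\sigma\le s\le t).$$

Fix any $A>1$ and $\vartheta\in(1/A,1)$. Put $T=At$ and $\varepsilon=c_0/(2g(\infty))$. For large $t$, define $z>0$ by $\int_0^Te^{zs}ds=\varepsilon/f(t)$. Then $zT/m\to1$, so eventually $z\le\vartheta/\sigma$. Splitting the integral at $\sigma$ and $t$,
$$\int_0^T(e^{zs}-1)f(s)\,ds\le e\int_0^\infty\min(1,s/\sigma)f(s)\,ds+\frac{e\eta}{1-\vartheta}+\varepsilon.$$
The first two terms tend to zero. So Corollary 3(c) applies for large $t$ and gives $k(At)\le2g(\infty)f(t)/\varepsilon$. For bounded $t$ the estimate is trivial. ∎

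**Proof of Theorem A.** For part 2, Proposition 5, (4) and Corollary 3(a) give $\kappa_i(At)\lesssim f_i(t)\le f(t)\lesssim\kappa(t)$.

For part 3, Corollary 3(b) and (4) give $1/g\asymp\sum_i1/g_i$.

For part 1, note that always $f=\sum_i f_i\lesssim\sum_i\kappa_i$. If $P$ satisfies (N), apply Proposition 5. Otherwise $P$ is critical, and by hypothesis so is each $P_i$. Take $\beta=\sum_i\kappa_i$ and $b=0$ in Lemma 4. By (3) and part 3, $B=\sum_i1/g_i\asymp1/g$ and $t\beta\le B$, so the lemma applies.

By monotonicity, the largest of the finitely many constants $A$ works throughout. ∎

**Proof of Corollary B.** Parabolicity is equivalent to the existence of compactly supported cut-offs of arbitrarily small energy, equal to $1$ on any given compact set [G2]. Thus $M$ is parabolic exactly when all $M_i$ are. So Theorem A(1) always applies. Also $g\asymp\min_ig_i$: in the parabolic case by Theorem A(3), and otherwise because both sides are bounded. This gives the first estimate.

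Assume now the two-sided condition, with $\delta<1$ as we may. For $T\ge t\ge1$,
$$g_i(T)\le g_i(t)+Ctk_i(t)(T/t)^{1-\delta}\lesssim(T/t)^{1-\delta}g_i(t).$$
Since $g_i\asymp1$ on $[0,1]$, each $P_i$ satisfies (N). Moreover $\kappa_i(At)\asymp\kappa_i(t)$ for each fixed $A$. Theorem A therefore gives $\kappa\asymp\sum_i\kappa_i$, which is (2).

On a Li–Yau manifold, $k_i(t)\asymp1/\mathrm{vol}_i(\sqrt t)$ and $g_i(t)\asymp h_i(\sqrt t)$ for $t\ge1$. Such a manifold is volume doubling. Being complete, connected and non-compact, it is also reverse doubling. These two properties give the two-sided condition, and (2) becomes (1) for $t\ge1$. For $t\le1$, both sides of (1) are comparable to $t^{-(\dim M)/2}$. ∎

**Proof of Theorem D.** The two operators have the same function $f$, and $\kappa_i\asymp k_i$. By Proposition 5 and Corollary 3(a), $k_1(At)\lesssim f(t)\lesssim k_2(t)$ for every $A>1$. In particular $\inf\sigma(P_2)=0$, and we may exchange the two operators. ∎

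## 5. Proof of Theorem C

As in [FKP], we use the ground state $\varphi>0$ of $P_0$, normalized by $\varphi(o)=1$. We need two known facts.

* The ratio $p_0(t,x,y)/p_0(t,o,o)$ tends to $\varphi(x)\varphi(y)$ as $t\to\infty$ ([ABJ, Corollary 2.7]; see [FKP, Remark 1]).
* The weighted manifold $(M_0,\varphi^2\mu_0)$ is parabolic. Hence there are cut-offs $\chi\in C_c^\infty(M_0)$, equal to $1$ near any given compact set, with $\int\varphi^2|\nabla\chi|^2d\mu_0$ arbitrarily small [G2].

Take corresponding compact sets $L,L_0$ as in Section 3, and identify $E=M\setminus L$ with $M_0\setminus L_0$. Choose a non-zero $0\le\rho\in C_c^\infty(\operatorname{int}L)$, and $0\le\rho_0\in C_c(M_0)$ positive on $\partial E$. Put
$$u=e^{-tP}\rho,\qquad u_0=e^{-tP_0}\rho_0,\qquad w=u*dg_0,\qquad m=k*dg_0.$$
Then $(\partial_t+P)w=k_0\rho$ and $w(0)=\rho$. By Lemma 1, $w\lesssim m$ on compact sets and $\langle\rho,w\rangle\asymp m$.

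Let $R(t)=\max_{[0,t]}m/k_0$. On $[0,t]\times\partial E$ we have $w\le CR(t)u_0$. In $E$, the function $w$ has zero initial data and is a subsolution of $\partial_t+P_0$, because $U\ge0$. Applying the maximum principle to the Dirichlet approximants $u_j*dg_0$ gives
$$w(s,x)\le CR(t)\,u_0(s,x)\qquad(x\in E,\ s\le t).\tag{7}$$

**Claim: $R$ is bounded.** Suppose not. Then there are $t_n\to\infty$ with
$$m_n:=m(t_n)=R(t_n)k_0(t_n),\qquad R(t_n)\to\infty.$$
Fix $S>0$ and let $I_n=[t_n-S,t_n]$. All limits below are uniform for $s\in I_n$.

Since $k_0(s)/k_0(t_n)\to1$, we have $k_0(s)=o(m_n)$ and $m(s)\le R(t_n)k_0(s)=(1+o(1))m_n$. Conversely, split the integral in
$$m(t_n)=k(t_n)+\int_0^{t_n}k(\tau)k_0(t_n-\tau)\,d\tau$$
at $\tau=t_n-s$. Monotonicity of $k$ and $k_0$ gives $m_n\le m(s)+Sk(0)k_0(s)$. Hence $m(s)/m_n\to1$.

Given $\varepsilon>0$, choose $\chi$ equal to $1$ near $L_0$ with $\int\varphi^2|\nabla\chi|^2\le\varepsilon$. Regard $\chi$ as a function on $M$, equal to $1$ on $L$. By the ratio limit and Lemma 1, $u_0(s)/k_0(s)$ converges to $\langle\rho_0,\varphi\rangle\varphi$, boundedly on compact sets. So (7) gives
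$$\int w(s)^2|\nabla\chi|^2\le(C\varepsilon+o(1))\,m_n^2,$$
with $C$ independent of $\chi$ and $S$.

Multiplying the equation for $w$ by $\chi^2w$ and integrating gives
$$\frac12\frac d{ds}\|\chi w\|^2+Q[\chi w]=\int w^2|\nabla\chi|^2+k_0\langle\rho,w\rangle.\tag{8}$$
By the spectral theorem and Cauchy–Schwarz,
$$\langle\rho,\psi\rangle^2\le Q[\psi]\int_0^\infty\langle\rho,u(t)\rangle\,dt.$$
The last integral is finite because $P$ is subcritical. Thus $Q[\chi w]\ge cm^2$, with $c>0$ independent of $\chi$.

Integrate (8) over $I_n$, divide by $m_n^2$, and let $n\to\infty$. Since $\|\chi w\|^2\le C_\chi m^2$, we obtain
$$cS\le C_\chi+C\varepsilon S.$$
Choosing first $\varepsilon<c/C$ and then $S$ large gives a contradiction. This proves the claim.

It follows that $w\lesssim u_0$ on $E$ and $w\lesssim k_0$ on $L$. Log-convexity gives $k_0(t)^2\le k_0(0)k_0(2t)$, so
$$\|w(t)\|^2\lesssim k_0(t)^2+\|u_0(t)\|^2\lesssim k_0(2t).$$
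On the other hand,
$$\|w(t)\|^2=\iint_{[0,t]^2}\langle\rho,u(2t-s-s')\rangle\,dg_0(s)\,dg_0(s')\gtrsim k(2t)\,g_0(t)^2.$$
Since $g_0(2t)\le2g_0(t)$, this proves $k\lesssim k_0/g_0^2$. The remaining assertions follow from Lemma 1(a) and (c). ∎

## 6. Proof of Theorem E

We use smooth potentials on $\mathbb R$ bounded in absolute value by $2$. Suppose two of them agree on $[-R,R]$. By the Feynman–Kac formula, their values of $p(t,0,0)$ differ by at most $e^{2t}(4\pi t)^{-1/2}$ times the probability that a Brownian bridge leaves $[-R,R]$. For fixed $t$ this tends to zero as $R\to\infty$.

Hence a strict inequality involving such values at a fixed time can be *frozen*: it survives all modifications outside a sufficiently large interval. Similar inductive schemes were used for Davies' ratio conjecture in [Ko, L]. Below, the freezing intervals are chosen to increase to $\mathbb R$ and to contain all earlier modifications.

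**Part 1.** Let $\psi$ be smooth and even, with $|\psi'|,|\psi''|\le1$, and put
$$P_\psi=-\partial_x^2+\psi''+\psi'^2.$$
Since $P_\psi e^\psi=0$, this operator is non-negative, and it is critical exactly when $\int_0^\infty e^{-2\psi}=\infty$.

If $\psi'=1$ near $+\infty$, then $P_\psi$ is subcritical, so $0$ is not an eigenvalue. Its essential spectrum is $[1,\infty)$. Its heat kernel therefore decays exponentially.

Given such a function $\psi_n$, choose $t_n\ge n$ with $p(t_n,0,0)<e^{-\sqrt{t_n}}$, and freeze this inequality. Beyond the freezing interval, let $\psi_{n+1}$ become constant on an interval long enough to contribute $1$ to $\int e^{-2\psi}$, and then let it resume slope $1$.

The limit $\psi$ gives a critical operator $P_0$ with $p_0(t_n,0,0)<e^{-\sqrt{t_n}}$ for all $n$. Now take $P=-\partial_x^2+W$ with $0\le W\in C_c^\infty$ and $W\neq0$. This operator is subcritical, and $k(t)\gtrsim t^{-3/2}$ for $t\ge1$ by Theorem A(2). Hence $k(t_n)/k_0(t_n)\to\infty$.

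**Part 2.** Fix $W$ as above with $W\le1$. Suppose that $0\le V_n\le1$, that $V_n=1$ at $0$ and near infinity, and that $V_n\not\equiv1$. Then the bottom of the spectrum of $-\partial_x^2+V_n$ is an eigenvalue below $1$. Ground states are positive, so adding $W$ strictly raises the bottom of the spectrum. Hence there is $t_n\ge n$ with
$$p_{V_n+W}(t_n,0,0)<\tfrac1n\,p_{V_n}(t_n,0,0).$$
Freeze this inequality. Obtain $V_{n+1}$ by making the potential vanish on an interval of length $n$ beyond the freezing interval.

The limit $V$ is non-negative and non-zero, so $P_1=-\partial_x^2+V$ and $P_2=P_1+W$ are subcritical. Both potentials vanish on arbitrarily long intervals, so both spectra start at $0$. By construction and Lemma 1(a), $k_2(t_n)/k_1(t_n)\to0$. ∎

## 7. Curved wedges

Let $a\in(0,1]$, and let $\theta\in C^1([0,\infty))$ have compactly supported derivative. The wedge $\Omega_\theta$ is the image of $\Pi=(0,\infty)\times(0,2\pi a)$ under $(r,\phi)\mapsto re^{i(\phi+\theta(r))}$. Let $P_\theta=-\Delta-(2a|x|)^{-2}$ on $\Omega_\theta$. Following [K], we transplant it to $L^2(\Pi,r\,dr\,d\phi)$, where its form is
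$$Q[\psi]=\int_\Pi\Big(|\partial_r\psi-\theta'\partial_\phi\psi|^2+\frac{|\partial_\phi\psi|^2-\psi^2/(4a^2)}{r^2}\Big)r\,dr\,d\phi,\qquad\psi\in C_c^1(\Pi).$$

**Theorem F.** *If $\theta'\ne0$, then $k_\theta(t)\asymp1/(t\log^2t)$ for $t\ge2$. For every sufficiently large continuous weight $\omega$,*
$$\frac{\|e^{-tP_\theta}\|_{L^2_\omega\to L^2}}{\|e^{-tP_0}\|_{L^2_\omega\to L^2}}\asymp\frac1{\log t}\qquad(t\ge2).$$
*In particular, [K, Conjecture 1] is true.*

*Proof.* Let $e_n(\phi)$, $n\ge1$, be the normalized Dirichlet sine functions. Write $\psi=\sum_n\psi_n(r)e_n$ and $\nu_n=\sqrt{n^2-1}/(2a)$. For the straight wedge, separation of variables gives, at a fixed point and for $t\ge1$,
$$p_0(t,x,x)=\frac{e^{-r^2/2t}}{2t}\sum_ne_n(\phi)^2I_{\nu_n}(r^2/2t)\asymp\frac1t,$$
because $\nu_1=0$. By Lemma 1(c), it remains to estimate $k=k_\theta$.

Choose $R$ large, with $\theta'=0$ on $[R-1,\infty)$, and put $\Pi_R=\Pi\cap\{r<R\}$. Let $Q_R$ be the part of $Q$ over $\Pi_R$. The local Hardy inequality [K, Proposition 5] states that $Q_R[\psi]\gtrsim\|\psi\|^2_{L^2(\Pi_R)}$.

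*The exterior.* For $0<\lambda\le1$ and given $\psi|_{\Pi_R}$, the infimum of the part of $Q[\psi]+\lambda\|\psi\|^2$ over $\{r>R\}$ is $\sum_n\Lambda_n\psi_n(R)^2$, where
$$\Lambda_n=\min_{y(R)=1}\int_R^\infty\big(y'^2+(\nu_n^2r^{-2}+\lambda)y^2\big)r\,dr.$$
For $n=1$ the minimizer is a multiple of the Bessel function $K_0(\sqrt\lambda\,r)$. Thus
$$1/\Lambda_1=\tfrac12\log(1/\lambda)+\text{const}+O(\sqrt\lambda).$$
For $n\ge2$ we have $\nu_n>1/2$ and
$$\nu_n\le\Lambda_n\le\nu_n+R\sqrt\lambda.$$
The lower bound follows from $ry'^2+\nu_n^2y^2/r\ge-2\nu_nyy'$. For the upper bound, take $y=(R/r)^{\nu_n}e^{-\sqrt\lambda(r-R)}$. Then
$$-y''-y'/r+(\nu_n^2r^{-2}+\lambda)y=-(2\nu_n-1)\sqrt\lambda\,y/r\le0,$$
so its energy is at most $-Ry'(R)=\nu_n+R\sqrt\lambda$.

*Reduction to rank one.* Let $X$ be the completion of the restrictions $\psi|_{\Pi_R}$ with respect to the form
$$q[\psi]=Q_R[\psi]+\sum_{n\ge2}\nu_n\psi_n(R)^2.$$
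This form controls $\|\psi\|^2_{L^2(\Pi_R)}$ and $\int_{R-1}^R|\psi_1'|^2dr$. Hence $\tau(\psi)=\psi_1(R)$ is a non-zero bounded functional on $X$. It is the limit in $X^*$ of the averages of $\psi_1$ over $(R-\varepsilon,R)$. Approximating these averages in $L^2$, we find $0\le\rho\in C_c(\Pi_R)$ with $(\rho,\tau)_{X^*}\ne0$.

After minimizing over the exterior, the form $Q+\lambda\|\cdot\|^2$ lies between $q+\Lambda_1\tau^2$ and $(1+C\sqrt\lambda)(q+\Lambda_1\tau^2)$. The variational formula for the resolvent and the rank-one inversion formula give
$$\langle\rho,(P_\theta+\lambda)^{-1}\rho\rangle=\|\rho\|_{X^*}^2-\frac{(\rho,\tau)_{X^*}^2}{1/\Lambda_1+\|\tau\|_{X^*}^2}+O(\sqrt\lambda).$$

*Return to time.* Subtract the values at $\lambda=1/t$ and $\lambda=2/t$, and use Lemma 1(b). For large $t$,
$$\int_0^\infty(e^{-s/t}-e^{-2s/t})k(s)\,ds\asymp\frac1{\log^2t}.$$
Restricting to $s\le t$ and using monotonicity gives $tk(t)\lesssim1/\log^2t$.

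Since $e^{-s/t}-e^{-2s/t}\le s/t$, this upper bound shows that the range $s\le\delta t$ contributes at most $C\delta/\log^2t$ for large $t$, with $C$ independent of $\delta$. The remaining range contributes at most $tk(\delta t)$. Fixing $\delta$ small gives $k(\delta t)\gtrsim1/(t\log^2t)$, which is the lower bound. ∎

## References

[ABJ] J.-P. Anker, P. Bougerol, T. Jeulin, *The infinite Brownian loop on a symmetric space*, Rev. Mat. Iberoam. 18 (2002).

[D] E. B. Davies, *Non-Gaussian aspects of heat kernel behaviour*, J. London Math. Soc. 55 (1997).

[FKP] M. Fraas, D. Krejčiřík, Y. Pinchover, *On some strong ratio limit theorems for heat kernels*, Discrete Contin. Dyn. Syst. 28 (2010).

[GP] D. Ganguly, Y. Pinchover, *On the equivalence of heat kernels of second-order parabolic operators*, arXiv:1606.08601.

[GMS] A. Graves-McCleary, L. Saloff-Coste, *Heat kernel estimates for Schrödinger operators with decay at infinity on parabolic manifolds*, arXiv:2501.04221.

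[G1] A. Grigor'yan, *Heat Kernel and Analysis on Manifolds*, AMS/IP, 2009.

[G2] A. Grigor'yan, *Analytic and geometric background of recurrence and non-explosion of the Brownian motion on Riemannian manifolds*, Bull. Amer. Math. Soc. 36 (1999).

[GIS1] A. Grigor'yan, S. Ishiwata, L. Saloff-Coste, *Heat kernel estimates on connected sums of parabolic manifolds*, arXiv:1608.01596.

[GIS2] A. Grigor'yan, S. Ishiwata, L. Saloff-Coste, *Geometric analysis on manifolds with ends*, arXiv:2007.15834.

[GIS3] A. Grigor'yan, S. Ishiwata, L. Saloff-Coste, *Poincaré constant on manifolds with ends*, arXiv:2205.06100.

[GS1] A. Grigor'yan, L. Saloff-Coste, *Dirichlet heat kernel in the exterior of a compact set*, Comm. Pure Appl. Math. 55 (2002).

[GS2] A. Grigor'yan, L. Saloff-Coste, *Heat kernel on manifolds with ends*, Ann. Inst. Fourier 59 (2009).

[Ko] G. Kozma, *A graph counterexample to Davies' conjecture*, Rev. Mat. Iberoam. 30 (2014).

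[K] D. Krejčiřík, *The Hardy inequality and the heat flow in curved wedges*, arXiv:1507.03627.

[KZ] D. Krejčiřík, E. Zuazua, *The Hardy inequality and the heat equation in twisted tubes*, J. Math. Pures Appl. 94 (2010).

[L] B. Li, *A two-ended warped product manifold does not satisfy the strong ratio limit property*, arXiv:2611.39394.

[M] M. Murata, *Positive solutions and large time behaviors of Schrödinger semigroups, Simon's problem*, J. Funct. Anal. 56 (1984).
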